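\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\diver}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

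\begin{document}
\title{The thermodynamic limit of level-3 large deviations\\ for the white-forced 2D Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Navier--Stokes system with linear friction on a torus of side $L$, driven by a homogeneous white-in-time force of finite correlation length. At every Reynolds number, we prove that the space-time empirical field satisfies a large deviations principle (LDP) with speed $tL^2$ as $t\to\infty$ and then $L\to\infty$. In particular, the Donsker--Varadhan pressure per unit area has a thermodynamic limit. The rate function dominates the Donsker--Varadhan entropy per unit volume and equals it at smooth laws with finite moments. The proof glues copies of the flow along strips. Its main ingredient is a bound, linear in the enstrophy, on the information needed to reconstruct the flow in a strip from the noise acting there.
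\end{abstract}
\tableofcontents

\section{Introduction}
This paper concerns large deviations of a randomly stirred fluid in a domain whose size tends to infinity. For an integer $L$, we consider on $\T_L=\R^2/L\Z^2$ the system
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\alpha u+\nabla\mathsf p=\partial_t\nabla^\perp(\phi*W),\qquad \diver u=0,\qquad u(0)=u_0 .
\end{equation}
Here $\nu,\alpha>0$ are arbitrary, $\nabla^\perp=(-\partial_2,\partial_1)$, $u$ has zero mean, and $W$ is a cylindrical Wiener process in $L^2(\T_L)$. The real function $\phi$ does not depend on $L$. We assume that, for some $c,\beta>0$,
\begin{equation}\label{phi}
\phi\in H^8(\R^2)\text{ has compact support},\qquad |\hat\phi(\xi)|\ge c(1+|\xi|)^{-\beta}.
\end{equation}
An example is the Bessel kernel of order $\beta>9$ multiplied by $\varrho*\varrho$, where $\varrho\in C_c^\infty$ is even and non-zero. For each $L$, the system \eqref{NS} is well posed and defines a Markov process \cite{KS12}.

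\subsection{Main results}
Let $\cX=L^2_{loc}(\R_+\times\R^2;\R^2)$, and let $\mathcal P(\cX)$ be the space of probability measures on $\cX$ with the weak topology. We regard $u$ as a periodic function on the plane, put $\theta_{s,x}u=u(s+\cdot,x+\cdot)$, and introduce the \emph{space-time empirical field}
\[
\zeta_{L,t}=\frac1{tL^2}\int_0^t\int_{\T_L}\delta_{\theta_{s,x}u}\,dx\,ds .
\]
Given $\kappa$, a sequence of triples $(L,t,u_0)$ with integer $L,t$ is called \emph{admissible} if $L\to\infty$, $t\ge L^\kappa$, and $L^{-1}\|u_0\|_{H^1(\T_L)}$ is bounded.

\begin{theorem}\label{T1}
Assume \eqref{phi}. There are $\kappa=\kappa(\beta)$ and a convex function $I:\mathcal P(\cX)\to[0,\infty]$ with compact level sets such that, along every admissible sequence,
\begin{align*}
\limsup\frac1{tL^2}\log\PP_{u_0}\{\zeta_{L,t}\in F\}&\le-\inf_FI\quad\text{for closed }F,\\
\liminf\frac1{tL^2}\log\PP_{u_0}\{\zeta_{L,t}\in O\}&\ge-\inf_OI\quad\text{for open }O.
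\end{align*}
\end{theorem}

The theorem covers the iterated limit $t\to\infty$, $L\to\infty$. Varadhan's lemma therefore shows that the pressure is extensive.

\begin{corollary}\label{C1}
For $V\in C_b(\cX)$, let $Q_L^\pm(V)$ be the upper and lower limits, as $t\to\infty$, of
\[
\frac1t\log\E_0\exp\int_0^t\int_{\T_L}V(\theta_{s,x}u)\,dx\,ds .
\]
Then $L^{-2}Q_L^\pm(V)\to Q(V):=\sup_\lambda\,(\langle V,\lambda\rangle-I(\lambda))$ as $L\to\infty$.
\end{corollary}

Our second theorem relates $I$ to the dynamics in the plane. A \emph{controlled flow} is a triple $(u,B,f)$ on a filtered probability space with the following properties. The process $B$ is a cylindrical Wiener process in $L^2(\R^2)$. The fields $u,f$ are progressively measurable and locally square integrable. The law of $(u,\dot B,f)$ is invariant under all $\theta_{s,x}$. Finally, $\diver u=0$, and $\omega=\curl u$ satisfies
\begin{equation}\label{plane}
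\partial_t\omega+\curl\diver(u\otimes u)-\nu\Delta\omega+\alpha\omega=\Delta\phi*(\dot B+f)
\end{equation}
in the sense of distributions. The \emph{cost} of the flow is $\frac12\E\int_{[0,1]^3}f^2$. Let $H(\lambda)$ be the infimum of the costs of controlled flows in which $u$ has law $\lambda$, with $\inf\emptyset=\infty$. This is the Donsker--Varadhan entropy per unit space-time volume, written in Girsanov form. We call $\lambda$ \emph{regular} if it is the law of $\nabla^\perp\psi$, where $\psi$ is a shift-invariant random field whose norm in $C([0,1];C^3([0,1]^2))$ has moments of all orders.

\begin{theorem}\label{T2}
If $I(\lambda)<\infty$, then $\lambda$ is the law of $u$ in a controlled flow of cost at most $I(\lambda)$. Thus $I\ge H$, and the zeros of $I$ are laws of stationary homogeneous solutions of the Navier--Stokes system in the plane. If $\lambda$ is regular, then $I(\lambda)=H(\lambda)$.
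\end{theorem}

\begin{remark}
No smallness is assumed, and we use no uniqueness property of the dynamics in the plane. We do not decide whether $I=H$ at non-regular laws, or whether the condition $t\ge L^\kappa$ can be dropped.
\end{remark}

\subsection{Literature review and scheme of the proof}
The long-time LDP for Markov processes goes back to Donsker and Varadhan \cite{DV83}. For the Navier--Stokes system it was proved by Gourcy \cite{Gou07} for rough noise, by Jak\v si\'c, Nersesyan, Pillet and Shirikyan \cite{JNPS15,JNPS18} for kicks, by Nersesyan \cite{Ner19} for smooth white noise, and by Nersesyan, Peng and Xu \cite{NPX23} for highly degenerate noise. Zhao \cite{Zha25}, whose paper is our starting point, obtained the level-3 LDP and the entropy formula for white noise in a bounded domain. See \cite{WHZ26} for a recent extension to the Boussinesq system. In these works the domain is fixed and the speed is $t$. They leave open how the rate function depends on the size of the system.

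The limit of large time and large volume is the setting in which dynamical phase transitions are defined \cite{Jac20}. Space-time LDPs are known for lattice particle systems \cite{DP93} and weakly coupled maps \cite{BB04}. Ebina \cite{Ebi24} treats spatial averages of stochastic heat and wave equations at fixed times. The large-volume limit for turbulent flows was discussed by Ruelle \cite{Rue82}, who, like Lieb \cite{Lie84}, bounded the rate of information creation by the energy dissipation. We know of no earlier space-time LDP for a fluid equation.

We follow the subadditivity method of Ruelle and Lanford \cite{Lan73}. It requires that a deviation on $\T_L$ be reproduced on a much larger torus at nearly the same cost per unit volume. The usual argument cuts the system into boxes and bounds a boundary term, and this fails here. An event of probability $e^{-ctL^2}$ controls only second moments, so the velocity may reach a power of $L$ on any cut. The Girsanov cost of forcing two flows to agree there is a high power of their amplitude. We therefore select copies of the flow that already agree. There are three steps.

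First, we remove the long-range effect of the pressure by conditioning on the large-scale Reynolds stress. Second, we show that the flow in a strip is determined, up to an error $L^{-p}$, by the noise in the strip and a finite message. Up to logarithms, the length of the message is the time integral of the enstrophy in the strip. This is a local and nonlinear counterpart of the Ruelle--Lieb bound; see \cite{CE99} for related $\varepsilon$-entropy estimates. Being quadratic in the flow, the length is controlled by the available moments. Third, we tile the large torus by overlapping copies which share both noise and messages on the overlaps. A feedback removes the remaining error.

Several tools are borrowed. The message is produced by a greedy procedure as in matching pursuit \cite{MZ93}. The $L^4$ bound in \eqref{dict} follows Ledoux \cite{Led03}. Conditionally independent gluing is familiar from entropy proofs of Sidorenko-type inequalities \cite{Sze14}. The feedback is of Foias--Prodi type \cite{FP67,KS12}.

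\subsection*{Structure of the paper}
Section~\ref{s2} proves exponential tightness. Section~\ref{s3} states a comparison between two tori, Proposition~\ref{block}, whose proof occupies Sections~\ref{s3}--\ref{s5}. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{s6} and~\ref{s7}. The appendices contain a priori estimates and facts about relative entropy.

\subsection*{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$ norm on the torus under consideration, and $B_n$ is the disc of radius $n$ about the origin. Constants $C,c$ do not depend on $L$ or $t$, and $L$ is always large. Exponents in $L^{O(1)}$ may depend on $\kappa$, but not on the parameters $p,\gamma$ introduced later. We put
\[
\mu=L^{-4/5},\qquad\delta=L^{7/10},\qquad d=\lfloor L^{9/10}\rfloor .
\]
\item Let $\Lambda=\alpha-\nu\Delta$ and $\cR=-\Delta^{-1}\curl\diver$. The symbol of $\cR$ is bounded, and we set it to zero at the origin. With $u=\nabla^\perp\psi$ and $\psi(0)$ of zero mean, \eqref{NS} reads
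\[
d\psi+\Lambda\psi\,dt=\cR(u\otimes u)\,dt+dY,\qquad Y=\phi*W .
\]
We write $\eta=\nabla^\perp Y$ and $\omega=\Delta\psi$.
\item For $j\in\Z^2$, $W_j$ is the restriction of $W$ to the cell $j+[0,1)^2$. The $Y_j=\phi*W_j$ are independent Wiener processes in $H^8$, supported within a bounded distance of $j$. A \emph{noise} on a union of cells is a family $(W_j)$, and $\PP$ also denotes the product Gaussian measure on noises.
\item Fix a smooth radial $m$ with values in $[0,1]$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Put $m_\mu=m(D/\mu)$ and $\cR_\mu=(1-m_\mu)\cR$. If $a$ is a smooth symbol of order at most $-1$, then $a(D/\mu)$ acts on every torus by convolution over the plane with a kernel $K$ satisfying
\begin{equation}\label{ker}
|K(x)|\le C_n\,\mu|x|^{-1}(1+\mu|x|)^{-n}\quad\text{for all }n .
\end{equation}
This applies to $m_\mu$ and to $\mu^2(1-m_\mu)\Delta^{-1}$.
\item $\cV$ is the space of bounded functions on $\cX$ that are Lipschitz for one of the seminorms of $L^2((0,n)\times B_n)$. It generates the topology of $\mathcal P(\cX)$.
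\item For an integer $i\ge0$, start from $\sigma_0=i$ and let $\sigma_{k+1}$ be the first time after $\sigma_k$ at which $\|\eta-\eta(\sigma_k)\|=\delta$. Let $\mathsf n_i$ be the number of these times in $(i,i+1]$. Let $\rho_i$ be the least positive integer with
\begin{align*}
\rho_i^2\ge L^2&+\sup_{[i,i+1]}\|u\|_{H^1}^2+\int_i^{i+1}\|u\|_{H^2}^2dt\\
&+\sum_j\|Y_j-Y_j(i)\|_{C^{1/4}([i,i+1];H^8)}^2+\delta^2\mathsf n_i .
\end{align*}
\end{itemize}

\section{Exponential tightness}\label{s2}
\begin{proposition}\label{tight}
Along an admissible sequence, $\zeta_{L,t}$ is exponentially tight with speed $tL^2$.
\end{proposition}
\begin{proof}
Put
\[
\Phi_n(u)=\|u\|_{L^2(0,n;H^1(B_n))}+\sup_{0<\tau<1}\tau^{-1/4}\|u(\cdot+\tau)-u\|_{L^2(0,n;H^{-4}(B_n))}.
\]
These functions are lower semicontinuous. For any numbers $a_n$, the set $\bigcap_n\{\Phi_n\le a_n\}$ is compact in $\cX$ by the Aubin--Lions--Simon lemma. Hence $\bigcap_n\{\lambda:\langle\Phi_n,\lambda\rangle\le a_n\}$ is compact in $\mathcal P(\cX)$.

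We have $\partial_t(u-\eta)=\nabla^\perp\cR(u\otimes u)-\Lambda u$. The symbol of $(1-\Delta)^{-2}\nabla^\perp\cR$ is a smooth function homogeneous of degree one, multiplied by $(1+|\xi|^2)^{-2}$. Its kernel is therefore $O((1+|x|)^{-3})$, and
\[
\int_{\T_L}\|\partial_t(u-\eta)\|_{H^{-4}(x+B_n)}dx\le C_n(\|u\|^2+L^2).
\]
Together with the H\"older bounds for the $Y_j$ contained in $\rho_i$, this gives
\[
\langle\Phi_n,\zeta_{L,t}\rangle\le C_n(tL^2)^{-1}\sum_{i<t+n+1}\rho_i^2 .
\]
By Lemma~\ref{apriori}(i), for large $K$ the last sum is at most $KL^2(t+n+1)$ for all $n$, outside an event of probability $Ce^{-cKtL^2}$.
\end{proof}

\section{Comparison of two tori and screening of the pressure}\label{s3}
Fix a finite vector $\bV$ of functions in $\cV$, depending only on the restriction of $u$ to $(0,n_0)\times B_{n_0}$. Put $T=L^{\kappa-1}$, where the integer $\kappa\ge3$ is chosen in Section~\ref{s5}. For a flow $u$ on any torus $\T$, define the block average
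\[
\cA(u)=\frac1{T|\T|}\int_0^{T-n_0}\int_\T\bV(\theta_{s,x}u)\,dx\,ds .
\]
With $C_0$ from Lemma~\ref{apriori}, let $\cB_L=\{u_0:\|u_0\|_{H^6(\T_L)}\le L^{3C_0+1}\}$. Let $\cG$ be the event that
\begin{equation}\label{good}
\sum_{i<T}\rho_i^2\le TL^2\log L,\qquad\rho_i\le L^3\quad\text{for }i<L\text{ and for }i=T-1 .
\end{equation}

\begin{proposition}\label{block}
There are an absolute constant $\kappa_1$, an integer $\kappa=\kappa(\beta)$, and numbers $\varepsilon_L\to0$ with the following property. Let $L$ be large, $u_0\in\cB_L$, and let $\Gamma$ be a closed ball such that
\[
\PP_{u_0}(\cG\cap\{\cA(u)\in\Gamma\})\ge e^{-\mathsf cTL^2}.
\]
Then, for all sufficiently large $L'$ and every $u_0'$ in the set $\cB'=\{u'\in L^2(\T_{L'}):\|u'\|\le L^{\kappa_1}L'\}$, the solution $u'$ on $\T_{L'}$ satisfies
\[
\PP_{u_0'}\{\dist(\cA(u'),\Gamma)\le\varepsilon_L,\ u'(T)\in\cB'\}\ge\exp\bigl(-((1+\varepsilon_L)\mathsf c+\varepsilon_L)TL'^2\bigr).
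\]
The numbers $\varepsilon_L$ do not depend on $u_0,\Gamma,\mathsf c$.
\end{proposition}

We fix $u_0,\Gamma,\mathsf c$ as in the proposition until the end of Section~\ref{s5}. For a deterministic matrix field $G(t,x)$, consider on $\T_L$ the \emph{screened equation}, with the initial condition given by $u_0$:
\begin{equation}\label{scr}
d\psi+\Lambda\psi\,dt=\bigl(\cR_\mu(u\otimes u)+\cR G\bigr)dt+dY,\qquad u=\nabla^\perp\psi .
\end{equation}
It is locally well posed in $H^3$, pathwise in the noise. Its maximal solution is thus an adapted function of the noise.

\begin{lemma}\label{screen}
There exist
\begin{itemize}
\item numbers $\bar\rho_i\ge L$ satisfying \eqref{good};
\item numbers $b_\ell$, one for each column and each row $\ell$ of cells, with $\sum_\ell b_\ell\le3TL^2\log L$;
\item a field $G$, piecewise constant in time, with frequencies in $\{|\xi|\le2\mu\}$,
\end{itemize}
such that the following holds. Let $\cE$ be the set of noises for which the solution of \eqref{scr} exists on $[0,T]$ and satisfies:
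\begin{enumerate}
\item[(a)] $\|\psi(t)\|_{H^7}+\max_j\|Y_j\|_{C^{1/4}([0,t];H^8)}$ is at most $L^{\kappa_1-1}$ for $t\le L$, and at most $L^{O(1)}$ for $t\le T$;
\item[(b)] $\|u(t)\|\le\bar\rho_i$ and $\|m_\mu(u\otimes u)(t)-G(t)\|\le CL^{-1/10}\bar\rho_i$ for $t\in[i,i+1)$;
\item[(c)] $\int_0^T\int_\ell\omega^2\le b_\ell$ for every $\ell$;
\item[(d)] $\cA(u)\in\Gamma$.
\end{enumerate}
Then $\bigl(-(TL^2)^{-1}\log\PP(\cE)\bigr)^{1/2}\le\sqrt{\mathsf c}+L^{-1/20}$. Here $\kappa_1\ge3$ is an absolute constant.
\end{lemma}
\begin{proof}
\step{Step 1: A small family of stresses.} Consider the solution of \eqref{NS} on $\cG$. It satisfies (a) by Lemma~\ref{apriori}(ii), since the mean of $\psi$ solves a linear equation driven by the mean of $Y$. Moreover,
\[
\int_i^{i+1}\|\partial_t(u-\eta)\|\,dt\le C\int_i^{i+1}(1+\|u\|_{H^2}^2)\,dt\le C\rho_i^2,\qquad\mathsf n_i\le\rho_i^2/\delta^2 .
\]
So $[i,i+1)$ splits into at most $C\rho_i^2/\delta$ intervals on which $u$ oscillates by at most $C\delta$ in $L^2$. The $C^{1/4}([0,T];L^2)$ norm of $u$ is $L^{O(1)}$. We may therefore take the endpoints in a fixed time grid with $L^{O(1)}$ points.

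The norm of $m_\mu:L^1\to L^2$ is at most $C\mu$. On each interval, $m_\mu(u\otimes u)$ thus oscillates by at most $C\mu\delta\rho_i=CL^{-1/10}\rho_i$. It takes values in a ball of radius $L^{O(1)}$ in a space of dimension at most $CL^{2/5}$. Replacing it on each interval by a point of a fixed $1$-net of this ball, we obtain a field $G$ satisfying (b) with $\bar\rho_i=\rho_i$. There are at most $CTL^{13/10}\log L$ intervals in total. Hence $G$ belongs to a deterministic family of at most $\exp(C_\kappa TL^{17/10}\log^2L)$ fields.

\step{Step 2: Conditioning.} The sequence $(\rho_i)$ and the integers $\lceil\int_0^T\int_\ell\omega^2\rceil$ take at most $L^{O(1)(T+L)}$ values on $\cG$. Hence there is a choice of $G,\bar\rho_i,b_\ell$ for which the solution of \eqref{NS} satisfies (a)--(d) on an event $E$ with
\[
\PP(E)\ge\exp(-\mathsf cTL^2-TL^{9/5}).
\]

\step{Step 3: Shift of the noise.} Define an adapted process $h$ by $\phi*h=\cR(m_\mu(u\otimes u)-G)$. The solution of \eqref{NS} with noise $W$ solves \eqref{scr} with noise $W+\int h$. By \eqref{phi}, on $E$ we have $\|h(t)\|\le CL^{-1/10}\bar\rho_i$ for $t\in[i,i+1)$. So the shifted noise also satisfies (a), once the exponents there are enlarged, and it belongs to $\cE$. Since $\int_0^T\|h\|^2\le CTL^{9/5}\log L$ on $E$, Lemma~\ref{shift} completes the proof.
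\end{proof}

\section{Information carried by a strip}\label{s4}
A \emph{strip} $S\subset\T_L$ is a union of $d$ consecutive columns, or of $d$ consecutive rows. Let $S^\circ$ be its middle third, and let $b_S$ be the sum of the $b_\ell$ over these columns or rows.

\begin{proposition}\label{code}
Let $p\ge1$ and let $L$ be large. For every strip $S$ there is a measurable map $\mathfrak m_S$ on $\cE$, taking at most $N_S$ values, where
\[
\log N_S\le C_p(b_S+TL^{1/2})\log^2L,
\]
with the following property. If two noises in $\cE$ coincide in $S$ and have the same value of $\mathfrak m_S$, then the corresponding solutions of \eqref{scr} satisfy
\[
\sup_{t\le T}\|\psi(t)-\psi'(t)\|_{C^3(S^\circ)}\le L^{-p}.
\]
\end{proposition}
\begin{proof}
It suffices to get the bound $L^{O(1)-p}$ in $L^2(S^\circ)$. The result then follows by interpolating with (a) and increasing $p$. Constants in this proof may depend on $p$ and $\gamma$.

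\step{Step 1: A weighted formulation.} Put $A=\mu^2-\Delta$ and $q=A\psi$, so that $u=\nabla^\perp A^{-1}q$. Since $u\cdot\nabla\psi=0$, we have $-\Delta\cR(u\otimes u)=u\cdot\nabla\omega=-u\cdot\nabla q$. Also $A(1-m_\mu)=-\Delta+\mu^2(1-m_\mu)+m_\mu\Delta$. Therefore \eqref{scr} becomes
\begin{gather*}
dq=(\cF(q)+A\cR G)\,dt+A\,dY,\\
\cF(q)=-\Lambda q-u\cdot\nabla q+\mu\diver\mathcal K(u\otimes u).
\end{gather*}
Here $\mu\mathcal K=-[\mu^2(1-m_\mu)\Delta^{-1}+m_\mu]J\diver$, and $J$ is the rotation for which $\curl=\diver J$. The operators $\mathcal K$, $\mu^2A^{-1}$ and $\mu\nabla^\perp A^{-1}$ all satisfy \eqref{ker}.

For a large exponent $\gamma$, to be chosen in Step 4, let
\[
w(x)=L^p(1+\mu\dist(x,S^\circ))^{-\gamma}.
\]
Then $|\nabla w|\le\gamma\mu w$ and $w(x)\le w(y)(1+\mu|x-y|)^\gamma$. By Young's inequality, the three operators above are bounded for the norm $\|w\,\cdot\|$, uniformly in $L$. Outside $S$, and on the supports of the $Y_j$ with $j\notin S$, we have
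\begin{equation}\label{wout}
w\le CL^{p-\gamma/10}.
\end{equation}
For $t\in[i,i+1)$, let $\mathcal C(t)$ be the set of $\hat q$ with $\|\hat q\|_{H^5}\le L^{O(1)}$ and $\|\nabla^\perp A^{-1}\hat q\|\le\bar\rho_i$. It is convex and compact in $L^2$. We fix the exponent so that $q(t)\in\mathcal C(t)$ on $\cE$. For $\hat q\in\mathcal C(t)$, write
\[
\hat u=\nabla^\perp A^{-1}\hat q,\qquad v=u-\hat u,\qquad Z=w(q-\hat q).
\]
The $W^{1,\infty}$ norms of $Z$ and $wv$ are bounded by a number $R=L^{p+O(1)}$.

\step{Step 2: A dictionary.} We construct a symmetric set $\mathcal D$ of at most $L^{C}$ unit vectors of $L^2$ such that, if $\langle Z,e\rangle\le1$ for all $e\in\mathcal D$, then
\begin{equation}\label{dict}
\|wv\|_{L^\infty}\le C\sqrt{\log L},\qquad\|Z\|_{L^4}^2\le C\sqrt{\log L}\,\|Z\|_{H^1}.
\end{equation}
Let $x$ run through a grid of mesh about $1/(2R)$.

Each component of $w(x)v(x)$ has the form $\langle Z,g\rangle$. By \eqref{ker}, $g$ is the periodization of a function bounded by $C|x-y|^{-1}(1+\mu|x-y|)^{-3}$. The disc $x+B_{1/R}$ contributes at most $C$ to $\langle Z,g\rangle$. The restriction of $g$ to the complement of this disc has norm at most $C\sqrt{\log L}$. We put these restrictions, normalized and with both signs, in $\mathcal D$. The first bound in \eqref{dict} then holds on the grid, and hence everywhere.

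We also put in $\mathcal D$ the normalized indicators of the discs $x+B_{2^{-j}}$ for $1\le2^j\le R$, with both signs. Let $Z_j(y)$ be the average of $Z$ over $y+B_{2^{-j}}$. Then $|Z_j|\le2^{j+1}$ everywhere, and $\|Z-Z_j\|\le2^{-j}\|\nabla Z\|$. So the set $\{|Z|>2^{j+2}\}$ has measure at most $2^{-4j}\|\nabla Z\|^2$. Summing over $j$ and using $|Z|\le R$, we get $\|Z\|_{L^4}^4\le C\log L\,\|Z\|_{H^1}^2$.

\step{Step 3: A one-sided estimate.} We claim that \eqref{dict} implies
\begin{equation}\label{one}
\langle w(\cF(q)-\cF(\hat q)),Z\rangle\le Ca(t)\log L,\qquad a(t):=\|\omega(t)\|_{L^2(S)}^2+\mu^2\bar\rho_i^2\ge1 .
\end{equation}
The linear term contributes at most $-(\alpha-\nu\gamma^2\mu^2)\|Z\|^2-\nu\|\nabla Z\|^2\le-c\|Z\|_{H^1}^2$. For the nonlinear terms, write
\[
u\cdot\nabla q-\hat u\cdot\nabla\hat q=\hat u\cdot\nabla(q-\hat q)-\diver(\omega v)+\mu^2v\cdot\nabla\psi
\]
and $u\otimes u-\hat u\otimes\hat u=u\otimes v+v\otimes\hat u$. We integrate by parts and use $\diver\hat u=0$. The three transport terms and the term with $\mathcal K$ are bounded, respectively, by constant multiples of
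\[
\mu\bar\rho_i\|Z\|_{L^4}^2,\quad\|wv\,\omega\|\,\|Z\|_{H^1},\quad\mu^2\bar\rho_i\|wv\|_{L^\infty}\|Z\|,\quad\mu\bar\rho_i\|wv\|_{L^\infty}\|Z\|_{H^1}.
\]
For large $\gamma$, \eqref{wout} gives $\|wv\,\omega\|\le\|wv\|_{L^\infty}\|\omega\|_{L^2(S)}+1$. By \eqref{dict}, each of the four terms is at most $C(a\log L)^{1/2}\|Z\|_{H^1}$. Young's inequality gives \eqref{one}.

\step{Step 4: The message.} Let $t_k=k\tau<T$, where $\tau$ is a negative integer power of $L$. Let $\Pi_k$ be the nearest-point projection onto $\mathcal C(t_k)$ for the norm $\|w\,\cdot\|$. It does not increase the distance to $q(t_k)$. Start from $\hat q=q(0)$, and at each time $t_k$ perform two operations.

\emph{Correction.} While some $e\in\mathcal D$ satisfies $\langle w(q(t_k)-\hat q),e\rangle>1$, take the first such $e$ in a fixed ordering. Record the pair $(k,e)$ and replace $\hat q$ by $\Pi_k(\hat q+e/w)$. Since $\|Z-e\|^2<\|Z\|^2-1$, each record lowers $\|Z\|^2$ by at least $1$. When the loop stops, \eqref{one} holds.

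\emph{Prediction.} Replace $\hat q$ by
\[
\Pi_{k+1}\Bigl(\hat q+\tau\cF(\hat q)+\int_{t_k}^{t_{k+1}}A\cR G\,dt+A\sum_{j\in S}\bigl(Y_j(t_{k+1})-Y_j(t_k)\bigr)\Bigr).
\]

Let $\mathfrak m_S$ be the list of all records. The successive values of $\hat q$ are determined by $\mathfrak m_S$ and the noise in $S$.

We estimate the growth of $\|Z\|^2$ in a prediction. By (a) and the equation, $q$ and $\cF(q)$ have norms $L^{O(1)}$ in $C^{1/4}([0,T];H^2)$ and $C^{1/4}([0,T];L^2)$, respectively. Apply the expression inside $\Pi_{k+1}$ to $q(t_k)$ in place of $\hat q$. By \eqref{wout}, the result differs from $q(t_{k+1})$ by at most $L^{p+O(1)}(\tau^{5/4}+L^{-\gamma/10})$ in the weighted norm. The norms of $Z$ and $w(\cF(q)-\cF(\hat q))$ are at most $L^{p+O(1)}$. Thus $\|Z\|^2$ increases by at most
\[
C\tau a(t_k)\log L+L^{2p+O(1)}(\tau^{5/4}+L^{-\gamma/10}).
\]
Choose first $\tau$ and then $\gamma$ so that the second term is at most $\tau$. We also take $\tau$ so small that $\tau\sum_ka(t_k)\le2\int_0^Ta\,dt$ and $\tau^{1/4}\le L^{-p}$.

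Summing over $k$ and using (c) and \eqref{good}, we find that at every stage
\[
\#\{\text{records}\}+\|Z\|^2\le C\log L\int_0^Ta\,dt\le C(b_S+TL^{1/2})\log L .
\]
There are at most $L^C$ possibilities for each record, which gives the bound on $N_S$. Moreover, $\|Z\|\le L^{O(1)}$, so
\[
L^p\|\psi(t_k)-A^{-1}\hat q\|_{L^2(S^\circ)}\le\|wA^{-1}(q-\hat q)\|\le C\mu^{-2}\|Z\|\le L^{O(1)} .
\]
Two noises as in the statement produce the same $\hat q$. The required bound follows at the times $t_k$, and between them by H\"older continuity.
\end{proof}

\section{Gluing}\label{s5}
In this section $p$ is large and fixed, and $L'\to\infty$ with $L$ fixed.

\subsection{Gluing of the noises}
Put $l=L-d$, and let $M$ be the least integer with $Ml+d\ge L'$. Consider the windows
\[
\square_n=ln+[0,L)^2,\qquad n\in\{0,\dots,M-1\}^2 .
\]
A noise on their union defines, for each $n$, a noise $W^n$ on $\T_L$: restrict to $\square_n$ and reduce the coordinates modulo $L$. The intersection of two adjacent windows reduces to a full strip $S$ of $\T_L$, and the two noises coincide in $S$. Let $\cE^*$ be the event that all $W^n$ belong to $\cE$, and that any two adjacent ones have the same message $\mathfrak m_S$ on their common strip.

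\begin{lemma}\label{star}
For large $L$ and $M\ge L$, we have $-\log\PP(\cE^*)\le M^2\bigl(-\log\PP(\cE)+TL^{39/20}\bigr)$.
\end{lemma}
\begin{proof}
Let $\mathbb Q=\PP(\cdot\,|\,\cE)$. We build a law on the first row of windows, adding one window at a time by Lemma~\ref{glue}. The shared variable is the noise in the overlap, and the label is its message. The hypothesis of that lemma holds because the last window and the new one both have law $\mathbb Q$ modulo $L$.

Reducing $x_2$ modulo $L$, we regard the result as a law on a cylinder. We now add one row at a time, each with this law. The label is the vector of the $M$ messages for the horizontal overlap.

The final law is carried by $\cE^*$. Let $S_a^1,S_a^2$ be the vertical and horizontal strips given by $[la,la+d)$ modulo $L$. The relative entropy of the final law is at most
\[
-M^2\log\PP(\cE)+M\sum_{0<a<M}\bigl(\log N_{S_a^1}+\log N_{S_a^2}\bigr).
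\]
Since $la\equiv-da$ modulo $L$, each column or row belongs to at most $Md/L+1$ of these strips. By Proposition~\ref{code}, the sum over $a$ is at most $CMTL^{19/10}\log^3L$. Finally, any law carried by $\cE^*$ has relative entropy at least $-\log\PP(\cE^*)$.
\end{proof}

\subsection{An approximate solution on the large torus}
Identify $\T_{L'}$ with $[0,L')^2$. Let $W'$ be the restriction of the noise to this square, and put $Y'=\phi*W'$ on $\T_{L'}$. Let $\psi^n,u^n,Y^n$ be the $L$-periodic fields associated with $W^n$ by \eqref{scr}.

Take a smooth partition of unity $(\chi_n)_{n\in\Z^2}$ of product form, consisting of translates of one function and with derivatives bounded uniformly in $L$. We require that its transitions occur within distance $1$ of the midlines of the overlaps. Define
\[
\tilde\psi=Y'+\sum_{\square_n\subset[0,L')^2}\chi_n(\psi^n-Y^n),\qquad\tilde u=\nabla^\perp\tilde\psi,\qquad\tilde X=\tilde u\otimes\tilde u .
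\]
All estimates in this subsection hold on $\cE^*$. By (a),
\begin{equation}\label{amp}
\|\tilde u(t)\|_{W^{1,\infty}}\le\mathsf a(t),\qquad\mathsf a(t)=L^{\kappa_1}\ \ (t\le L),\qquad\mathsf a(t)=L^{O(1)}\ \ (t>L).
\end{equation}
Let $U=[2L,L'-2L]^2$. Since $Y^n=Y'$ on $\supp\chi_n$, we have $\tilde\psi=\sum\chi_n\psi^n$ within distance $d$ of $U$.

Suppose that $x\in U\cap\supp\chi_n$, $|y-x|\le d/7$ and $y\in\supp\chi_{n'}$. In each direction in which $n'$ differs from $n$, the point $y$ lies in the middle third of the corresponding overlap. Applying Proposition~\ref{code} at most twice, we get
\begin{equation}\label{close}
\|\tilde\psi-\psi^n\|_{C^3(x+B_{d/7})}\le CL^{-p}.
\end{equation}
Since $\mu d\ge cL^{1/10}$, it follows from \eqref{ker} that, at such a point $x$,
\begin{equation}\label{close2}
|\Lambda(\tilde\psi-\psi^n)|+|\cR_\mu(\tilde X-u^n\otimes u^n)|+|m_\mu(\tilde X-u^n\otimes u^n)|\le L^{O(1)-p}.
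\end{equation}

Let $G'$ be obtained by restricting the $L$-periodic field $G$ to $[0,L')^2$ and applying $m_{2\mu}$ on $\T_{L'}$. The normalized Fourier energy distribution of the restriction of a plane wave $e^{i\xi\cdot x}$ converges to $\delta_\xi$ as $L'\to\infty$. For $\xi=0$ it equals $\delta_0$. The field $G$ involves finitely many plane waves, $m(\xi/2\mu)=1$ at their frequencies, and the symbol of $\cR$ is continuous away from $0$. Hence, uniformly in $t$,
\begin{equation}\label{GG}
\|G'-G\|_{L^2([0,L')^2)}+\|\cR G'-\cR G\|_{L^2([0,L')^2)}=o(L').
\end{equation}
Here $\cR G$ is computed on $\T_L$ and $\cR G'$ on $\T_{L'}$.

Put $g=\cR(G'-m_\mu\tilde X)$, and define the residual $r$ by
\begin{equation}\label{approx}
\partial_t(\tilde\psi-Y')+\Lambda\tilde\psi=\cR\tilde X+g+r .
\end{equation}
Note that $\cR\tilde X+g=\cR_\mu\tilde X+\cR G'$. By \eqref{scr}, on $U$ we have
\[
r=\sum_n\chi_n\bigl[\Lambda(\tilde\psi-\psi^n)-\cR_\mu(\tilde X-u^n\otimes u^n)\bigr]+\cR G-\cR G' .
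\]
Outside $U$, which is a set of area $O(LL')$, the function $r-\cR G+\cR G'$ is bounded by $L^{O(1)}$. Thus \eqref{close2} and \eqref{GG} give, for large $L'$,
\begin{equation}\label{res}
\|r(t)\|\le L^{O(1)-p}L' .
\end{equation}
The frequencies of $g$ lie in $B_{4\mu}$. So $g=\phi*h_1$ with $\|h_1\|\le C\|G'-m_\mu\tilde X\|$. We apply (b) to each $u^n$ and use \eqref{close2}, \eqref{GG} and \eqref{good}. For large $p$ and $L'$, this yields
\begin{equation}\label{h1}
\int_0^T\|h_1\|^2dt\le CM^2L^{-1/5}\sum_{i<T}\bar\rho_i^2+TL'^2/L\le L^{-1/6}TL'^2 .
\end{equation}

\subsection{Correction by a feedback}
Let $P_N$ be the projection onto the frequencies $1/N\le|\xi|\le N$.

\begin{lemma}\label{feed}
There is $C_*=C_*(\nu,\alpha)$ such that the following holds on any torus. Let $\mathsf a\ge1$, $N=C_*\mathsf a$, $\|\tilde u\|_{W^{1,\infty}}\le\mathsf a$ and $v=\nabla^\perp\varphi$. Then
\[
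\Bigl|\int(v\cdot\nabla)\tilde u\cdot v\Bigr|\le\frac\alpha2\|v\|^2+\frac\nu2\|\nabla v\|^2+\nu N^2\|P_Nv\|^2 .
\]
Moreover, $\nu N^2P_N\varphi=\phi*h$ with $\|h\|\le CN^{\beta+3}\|v\|$.
\end{lemma}
\begin{proof}
Write $v=v_0+v_1$, where $v_0$ contains the frequencies below $1/N$. An integration by parts bounds the term quadratic in $v_0$ by $\mathsf aN^{-1}\|v_0\|^2$. The other terms are bounded by $\frac\alpha4\|v_0\|^2+C\mathsf a^2\|v_1\|^2$. The last two terms on the right-hand side of the claimed inequality sum to at least $\frac\nu2N^2\|v_1\|^2$. This proves the inequality for large $C_*$. The bound on $h$ follows from \eqref{phi} and $\|P_N\varphi\|\le N\|v\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
Put $N=C_*\mathsf a(t)$, with $\mathsf a$ as in \eqref{amp}. Let $\psi'$ solve, with the initial condition given by $u_0'$,
\[
\partial_t(\psi'-Y')+\Lambda\psi'=\cR(u'\otimes u')+g-\nu N^2P_N(\psi'-\tilde\psi),\qquad u'=\nabla^\perp\psi' .
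\]
We switch off the last two terms as soon as some $\|\psi^n\|_{H^3}$ exceeds twice the larger bound in (a). This does not happen on $\cE^*$. Then $u'$ is the solution of \eqref{NS} on $\T_{L'}$ with noise $W'+\int(h_1-h_2)$, where $\phi*h_2=\nu N^2P_N(\psi'-\tilde\psi)$. The shift is adapted to the noise on the union of the windows.

On $\cE^*$, by \eqref{approx} and Lemma~\ref{feed}, the difference $v=u'-\tilde u$ satisfies
\begin{equation}\label{verr}
\frac d{dt}\|v\|^2+\alpha\|v\|^2\le\nu^{-1}\|r\|^2 .
\end{equation}
Since $\|v(0)\|\le2L^{\kappa_1}L'$, \eqref{res} gives
\begin{equation}\label{vsmall}
\|v(t)\|^2\le\bigl(4L^{2\kappa_1}e^{-\alpha t}+L^{O(1)-2p}\bigr)L'^2 .
\end{equation}
Choose an integer $\kappa\ge(2\beta+8)\kappa_1+3$, and then choose $p$ large. By Lemma~\ref{feed},
\[
\int_0^L\|h_2\|^2dt\le CL^{1+(2\beta+8)\kappa_1}L'^2,\qquad\int_L^T\|h_2\|^2dt\le L^{O(1)}\bigl(e^{-\alpha L}+L^{-2p}\bigr)L'^2 .
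\]
Both are at most $CTL'^2/L$. In view of \eqref{h1}, we get $\int_0^T\|h_1-h_2\|^2\le CL^{-1/6}TL'^2$ on $\cE^*$.

We check that on $\cE^*$ the flow $u'$ has the required properties. By (b) and \eqref{good}, $\|u^n(T)\|\le L^3$. So $\|\tilde u(T)\|\le CL^2L'$, and $u'(T)\in\cB'$ by \eqref{vsmall}.

Next, for $x$ outside a proportion $O(d/L+L/L')$ of $\T_{L'}$, the field $\tilde u$ coincides on $x+B_{n_0}$ with one of the $u^n$. Hence $\cA(\tilde u)$ is within $O(d/L)$ of the mean of the vectors $\cA(u^n)$. This mean lies in $\Gamma$ by (d). Finally, $|\cA(u')-\cA(\tilde u)|\le C/L$: use the boundedness of $\bV$ for $t\le L$, and its Lipschitz property and \eqref{vsmall} for $t>L$.

Lemmas~\ref{screen}, \ref{star} and \ref{shift} now give the stated probability bound, because $ML/L'\to L/l$ as $L'\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{s6}
For a finite vector $\bV$ of functions in $\cV$, a point $y$ and $\epsilon>0$, let $O_\epsilon=\{\lambda:|\langle\bV,\lambda\rangle-y|<\epsilon\}$. These sets form a base of the topology. We prove that, for any two admissible sequences,
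\begin{equation}\label{RL}
\liminf\frac1{t'L'^2}\log\PP_{u_0'}\{\zeta_{L',t'}\in O_{4\epsilon}\}\ge\limsup\frac1{tL^2}\log\PP_{u_0}\{\zeta_{L,t}\in O_\epsilon\}=:-a .
\end{equation}
We may assume that $a<\infty$, and pass to a subsequence attaining the upper limit. The symbol $o(1)$ refers to this subsequence.

\step{Step 1: Cutting into blocks.} By Lemma~\ref{apriori}(i), we may intersect the event $\{\zeta_{L,t}\in O_\epsilon\}$ with $\{\sum_{i<t}\rho_i^2\le tL^2\sqrt{\log L}\}$ without changing $a$. For an offset $s\in\{1,\dots,T\}$, consider the blocks $[s+jT,s+(j+1)T]\subset[0,t]$. Call a block \emph{good} if $\rho_{s+jT-1}\le L^3$ and the translate of $\cG$ to this block occurs. By Lemma~\ref{apriori}(ii), a good block starts in $\cB_L$.

At most $t/(T\sqrt{\log L})$ blocks violate the first condition in \eqref{good}. At most $tL^{-4}\sqrt{\log L}$ indices $i$ satisfy $\rho_i>L^3$, and each of them violates one of the other conditions for at most $L+2$ pairs $(s,j)$. Averaging over $s$, we see that for some offset all but $o(t/T)$ blocks are good.

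Fix a finite $\epsilon$-net of the possible values of $\cA$. For a point $z$ of the net, define $\mathsf c(z)$ by
\[
\sup_{u_0\in\cB_L}\PP_{u_0}(\cG\cap\{|\cA(u)-z|\le\epsilon\})=e^{-\mathsf c(z)TL^2}.
\]
Record the offset, the set of good blocks, and for each good block a point of the net within $\epsilon$ of its block average. There are at most $TC^{t/T}=e^{o(tL^2)}$ such itineraries. By the Markov property, an itinerary with points $z_1,\dots,z_J$ has probability at most $\exp(-TL^2\sum\mathsf c(z_j))$. Since $t/T\ge L$, the vector $\langle\bV,\zeta_{L,t}\rangle$ is within $o(1)$ of the mean of the averages over the good blocks. Hence there is a list $z_1,\dots,z_J$ with
\begin{equation}\label{list}
\frac1J\sum_j\mathsf c(z_j)\le a+o(1),\qquad\Bigl|\frac1J\sum_jz_j-y\Bigr|\le2\epsilon+o(1).
\end{equation}

\step{Step 2: Repeating the list.} Fix a large $L$ and such a list. For each $z_j$, choose $u_0\in\cB_L$ attaining at least half of the supremum above. Far enough along the second sequence, $u_0'\in\cB'$. Apply Proposition~\ref{block} on the successive intervals $[kT,(k+1)T]$, running cyclically through the list, and use the Markov property. Letting $L',t'\to\infty$ and then $L\to\infty$, we obtain \eqref{RL}.

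\step{Step 3: Conclusion.} Define $I(\lambda)$ as the supremum of
\[
-\limsup\,(tL^2)^{-1}\log\PP_{u_0}\{\zeta_{L,t}\in O\}
\]
over the basic neighborhoods $O$ of $\lambda$. By \eqref{RL}, this value does not change if the upper limit is replaced by the lower limit, and it does not depend on the admissible sequence. Equality of the two suprema implies the weak LDP with rate function $I$ \cite[Theorem 4.1.11]{DZ10}. Together with exponential tightness (Proposition~\ref{tight}), this gives the full LDP and the compactness of the level sets \cite[Lemma 1.2.18]{DZ10}.

It remains to prove convexity. Let $I(\lambda_0),I(\lambda_1)<\infty$. The lower bound holds along the whole sequence. So Step 1 provides, for the same $L$, lists satisfying \eqref{list} with $y=\langle\bV,\lambda_k\rangle$ and $a=I(\lambda_k)$, for $k=0,1$. Repeat them until they have equal lengths, concatenate them, and apply Step 2. This gives $I(\frac12(\lambda_0+\lambda_1))\le\frac12(I(\lambda_0)+I(\lambda_1))$. Since $I$ is lower semicontinuous, it is convex.\qed

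\section{Proof of Theorem~\ref{T2}}\label{s7}
\step{Step 1: Construction of a controlled flow.} Let $I(\lambda)<\infty$. By the lower bound and a diagonal argument, there is an admissible sequence and there are events $E$ with $-\log\PP(E)\le(I(\lambda)+o(1))tL^2$, on which $\zeta_{L,t}$ is within $o(1)$ of $\lambda$ in the dual-Lipschitz metric. By Lemma~\ref{foll}(i), under $\PP(\cdot\,|\,E)$ we have $W=B+\int f$, where $B$ is a Wiener process and $\frac12\E\int_0^\infty\|f\|^2=-\log\PP(E)$.

Shift $(u,\dot B,f)$ by an independent uniform point of $[0,t]\times\T_L$. The law of the first component converges to $\lambda$. The second is a white noise on any fixed bounded set, once $L$ is large. The third is bounded in mean square on bounded sets. So the joint laws are tight, the last two components being regarded as elements of local Sobolev spaces of negative order.

Any limit is shift-invariant. It satisfies \eqref{plane}, because $u\mapsto u\otimes u$ is continuous from $\cX$ to $L^1_{loc}$. Its cost is at most $I(\lambda)$ by lower semicontinuity. The increments of $B$ after time $s$ are independent of the triple up to time $s$, and this property passes to the limit. The limit is therefore a controlled flow. If $I(\lambda)=0$, then $f=0$.

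\step{Step 2: The stream function of a regular flow.} Let $\lambda$ be regular, and let $(u,B,f)$ be a controlled flow with this law and finite cost $\mathsf c$. We must show that $I(\lambda)\le\mathsf c$. Fourier multipliers act on square integrable homogeneous fields through the spectral representation. A bar denotes the component at frequency zero, that is, the spatial mean.

Subtract $\bar\psi$ from $\psi$. Then $\psi(s)$ is a function of $u(s)$, so it is adapted, and its moments remain finite. Replace $f$ by $f-\bar f$, which does not affect \eqref{plane} and does not increase the cost. Put $X=u\otimes u$ and $W=B+\int f$. Then
\[
d\psi+\Lambda\psi\,ds=\cR X\,ds+\phi*dW .
\]
Indeed, after testing in time, the difference of the two sides is a harmonic homogeneous field with no component at frequency zero.

\step{Step 3: Transfer to a torus.} In this step and the next, $\mu>0$ is a small number independent of $L$, and $t=L^\kappa$. Identify $\T_L$ with $[0,L)^2$, and let primes denote the restrictions of $W,B,f$ to this square. Take a cut-off $\chi$ supported in the square, with uniformly bounded derivatives. We require that $\chi=1$ outside a strip of bounded width along the boundary, and that $\chi\,\phi*W=\chi\,\phi*W'$.

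Put $\tilde\psi=\chi\psi$, $\tilde u=\nabla^\perp\tilde\psi$ and $\tilde X=\tilde u\otimes\tilde u$. On $\T_L$,
\[
d\tilde\psi+\Lambda\tilde\psi\,ds=(\cR\tilde X+g+r)\,ds+\phi*dW'-(1-\chi)\,\phi*dB',
\]
where
\begin{align*}
g&=m_{2\mu}(\chi\,m_\mu\cR X)-m_\mu\cR\tilde X,\\
r&=[\Lambda,\chi]\psi-(1-\chi)\,\phi*f'+(\chi\cR_\mu X-\cR_\mu\tilde X)+(1-m_{2\mu})(\chi\,m_\mu\cR X).
\end{align*}
We use \eqref{ker}, stationarity, and the identity $(1-m_{2\mu})m_\mu=0$. They show that $\E|r(s,x)|^2\le C_\mu(1+\dist(x,\partial[0,L]^2))^{-2}$. So $\E\|r\|^2\le C_\mu L$.

Since $\cR$ annihilates constants, $\|g\|\le\|\chi\,m_\mu\cR X\|+C\|m_\mu\tilde X-\bar X\|$. Hence $\E\|g\|^2\le C\varepsilon(\mu)L^2+C_\mu L$. Here $\varepsilon(\mu)$ is the spectral mass of $X$ in $\{0<|\xi|\le2\mu\}$, which tends to zero with $\mu$.

\step{Step 4: Feedback and duality.} Put $\mathsf a=L^{1/(4\beta+12)}$ and $N=C_*\mathsf a$. Let $\sigma$ be the first time at which $\|\tilde u\|_{W^{1,\infty}}\ge\mathsf a$. All moments are finite, so $\PP\{\sigma\le2t\}\to0$. Let $u'=\nabla^\perp\psi'$ solve \eqref{NS} on $\T_L$, starting from zero, with noise $W'+\int h$. Here $\phi*h=g-\nu N^2P_N(\psi'-\tilde\psi)$ up to time $\sigma$, and $h=0$ afterwards.

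For $v=u'-\tilde u$, the It\^o formula gives \eqref{verr} up to time $\sigma$, with two additional terms: a martingale, and a correction of size $CL$. Thus $\E\int_0^{\sigma\wedge2t}\|v\|^2\le C_\mu Lt$. By Lemma~\ref{feed}, the feedback part of $h$ has mean square integral at most $C_\mu L^{3/2}t$.

Let $V\in\cV$ depend on the window $(0,n)\times B_n$, and let $\zeta'$ be the empirical field of $u'$. The above estimates give $\E\langle V,\zeta'\rangle\to\langle V,\lambda\rangle$. By Lemma~\ref{foll}(ii),
\[
\log\E_0\,e^{tL^2\langle V,\zeta_{L,t}\rangle}\ge tL^2\,\E\langle V,\zeta'\rangle-\frac12\E\int_0^{t+n}\|f'+h\|^2ds .
\]
Divide by $tL^2$, and let $L\to\infty$ and then $\mu\to0$. By Theorem~\ref{T1} and Varadhan's lemma, $Q(V)\ge\langle V,\lambda\rangle-\mathsf c$.

Extend $I$ by $+\infty$ to the finite signed measures, with the weak topology induced by $\cV$. It is convex and has compact level sets, so it equals its double Legendre transform. Therefore $I(\lambda)=\sup_{V\in\cV}(\langle V,\lambda\rangle-Q(V))\le\mathsf c$.\qed

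\appendix
\section{A priori estimates}
\begin{lemma}\label{apriori}
There are constants $c,C,K_0$ independent of $L$, and an absolute constant $C_0$, such that:
\begin{enumerate}
\item[(i)] if $\|u_0\|_{H^1}^2\le tL^2$ and $K\ge K_0$, then $\PP_{u_0}\{\sum_{i<t}\rho_i^2>KtL^2\}\le e^{-cKtL^2}$;
\item[(ii)] $\|u(i+1)\|_{H^6}\le C\rho_i^{C_0}$, and $\sup_{[i,i+1]}\|u\|_{H^6}\le C(\rho_i+\|u(i)\|_{H^6})^{C_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On the torus, the nonlinearity conserves $\|u\|_{H^1}^2=\|u\|^2+\|\omega\|^2$. The covariance of $\eta$ in $H^1$ has trace at most $CL^2$ and operator norm at most $C$. Apply the It\^o formula to $e^{\alpha(s-i)}\|u(s)\|_{H^1}^2$ on $[i,i+1]$. The martingale part $\mathsf M$ satisfies $d\langle\mathsf M\rangle\le C\|u\|_{H^1}^2ds$. For small $c$ and $s\in[i,i+1]$, we obtain
\[
e^{\alpha(s-i)}\|u(s)\|_{H^1}^2+c\int_i^s\|u\|_{H^2}^2\le\|u(i)\|_{H^1}^2+CL^2+\mathsf S_i,
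\]
where $\mathsf S_i=\sup_{[i,i+1]}(\mathsf M-c\langle\mathsf M\rangle)$. By the exponential martingale inequality, the conditional expectation of $e^{c\mathsf S_i}$ given the past is at most $2$. Iterating in $i$, we see that the terms of $\sum_{i<t}\rho_i^2$ involving $u$ are bounded by $C(tL^2+\sum_i\mathsf S_i)$.

The squared H\"older norms of the $Y_j$ are $tL^2$ independent, identically distributed variables. By Fernique's theorem, they have a finite exponential moment.

Finally, let $\sigma(s)$ be the last $\sigma_k$ before $s$. The It\^o formula gives
\[
\delta^2\mathsf n_i\le CL^2+2\int_i^{i+1}\langle\eta(s)-\eta(\sigma(s)),d\eta(s)\rangle .
\]
The martingale has bracket at most $C\delta^2$, so $\E e^{\delta^2\mathsf n_i}\le e^{CL^2}$. The $\mathsf n_i$ are independent. The exponential Chebyshev inequality, applied to each of the three sums, proves (i).

(ii) On $[i,i+1]$, put $\eta_i=\eta-\eta(i)$, so that $\|\eta_i\|_{H^7}\le C\rho_i$. Then
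\[
(\partial_t+\Lambda)(u-\eta_i)=\nabla^\perp\cR(u\otimes u)-\Lambda\eta_i .
\]
For $k\ge1$ we have $\|u\otimes u\|_{H^{k-1/4}}\le C\|u\|_{H^k}^2$. The semigroup $e^{-s\Lambda}$ gains $7/4$ derivatives with norm at most $Cs^{-7/8}$. Both bounds are uniform in $L$. By Duhamel's formula, a bound for $u$ in $H^k$ with $k\le11/2$ thus gives a quadratic bound in $H^{k+1/2}$ after a delay of $1/20$. No delay is needed if $u(i)\in H^6$, provided that its norm is added to the bound. Ten steps, starting from $k=1$, prove both estimates.
\end{proof}

\section{Basic properties of the relative entropy}
Here $\Ent$ denotes the relative entropy with respect to the product measure on the relevant space.

\begin{lemma}\label{shift}
Let $h$ be progressively measurable. Suppose that, on an event $E$, we have $\int_0^T\|h\|^2\le\mathsf D$ and $W+\int h\in E'$, where $\mathsf D$ is a constant. Then
\[
\sqrt{-\log\PP(E')}\le\sqrt{-\log\PP(E)}+\sqrt{\mathsf D/2}.
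\]
\end{lemma}
\begin{proof}
By stopping $h$, we may assume that the bound on $h$ holds everywhere. Put $\mathsf Z=\exp(-\int h\,dW-\frac12\int\|h\|^2)$. Girsanov's theorem gives $\PP(E')\ge\E(\mathsf Z1_E)$. Also $\E\mathsf Z^{-a}\le e^{a(a+1)\mathsf D/2}$ for $a>0$. By H\"older's inequality, $\PP(E)^{1+1/a}\le\PP(E')e^{(1+a)\mathsf D/2}$. It remains to optimize in $a$.
\end{proof}

\begin{lemma}\label{glue}
Let $(\Omega_i,\pi_i)$, $i=1,2,3$, be probability spaces, and let $\mathbb Q\ll\pi_1\otimes\pi_2$ and $\mathbb Q'\ll\pi_2\otimes\pi_3$. Let $\mathfrak m(x_1,x_2)$ and $\mathfrak m'(x_2,x_3)$ be labels with values in a set of $N$ elements. Suppose that the law of $(x_2,\mathfrak m)$ under $\mathbb Q$ equals that of $(x_2,\mathfrak m')$ under $\mathbb Q'$. Then there is a law $\mathbb Q''$ on $\Omega_1\times\Omega_2\times\Omega_3$ with marginals $\mathbb Q$ and $\mathbb Q'$, under which $\mathfrak m=\mathfrak m'$ almost surely, and such that
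\[
\Ent\mathbb Q''\le\Ent\mathbb Q+\Ent\mathbb Q'+\log N .
\]
\end{lemma}
\begin{proof}
Let $F,F'$ be the densities of $\mathbb Q,\mathbb Q'$. Let $F_0$ be the density of the common law, with respect to the product of $\pi_2$ and the counting measure. Let $\mathbb Q''$ have density $FF'1_{\{\mathfrak m=\mathfrak m'\}}/F_0(x_2,\mathfrak m)$. Integration in $x_3$ or in $x_1$ shows that it has the required marginals. By Jensen's inequality, $-\E\log F_0\le\log\E F_0^{-1}\le\log N$.
\end{proof}

The last lemma is due to F\"ollmer and to Bou\'e and Dupuis; see \cite{Leh13}.

\begin{lemma}\label{foll}
(i) Under a law $\mathbb Q$ of finite relative entropy with respect to the Wiener measure, the coordinate process equals $B+\int f$. Here $B$ is a Wiener process, $f$ is adapted, and $\frac12\E\int\|f\|^2=\Ent\mathbb Q$.

(ii) If $B$ is a Wiener process for some filtration, $f$ is adapted, and $\Phi$ is bounded and measurable, then $\log\E e^{\Phi(B)}\ge\E\,\Phi(B+\int f)-\frac12\E\int\|f\|^2$.
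\end{lemma}

\end{document}
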